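\documentclass[11pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,titlesec}

\renewcommand\thesubsection{\thesection.\Alph{subsection}}
\titleformat{\subsection}[runin]{\bfseries}{\thesubsection}{0.3em}{}[]

\newtheorem{mainthm}{Theorem}
\newtheorem*{prob}{Problem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\IBr}{\operatorname{IBr}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\barF}{\overline{\mathbb{F}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
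\newcommand{\bG}{\mathbf{G}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\tbG}{\tilde{\mathbf{G}}}
\newcommand{\tbL}{\tilde{\mathbf{L}}}
\newcommand{\tL}{\tilde{L}}
\newcommand{\hN}{\hat{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\group}[1]{\langle#1\rangle}

\begin{document}

\title{Characters of Levi subgroups of finite reductive groups extend to their inertia groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\bL$ be any $F$-stable Levi subgroup of a connected reductive group $\bG$.
We prove that every irreducible ordinary or Brauer character of $\bL^F$ extends to its inertia group in $N_{\bG^F}(\bL)$.
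For ordinary characters we also prove a version with field and graph automorphisms.
It follows that the $2$-cocycle in the endomorphism algebras of modular Harish-Chandra theory is always trivial.
\end{abstract}


\section{Introduction}\label{sec:intro}

Let $\bG$ be a connected reductive group over $\barF_p$ with a Steinberg endomorphism $F$.
Let $\bL$ be an $F$-stable Levi complement of a parabolic subgroup, where the parabolic subgroup need not be $F$-stable.
Put $G=\bG^F$, $L=\bL^F$ and $N=N_G(\bL)$.
The following question arises in Harish-Chandra theory \cite{HL80,GHM96} and on the local side of the counting conjectures for groups of Lie type \cite{Ma14,BS20,Ro24}.

\begin{prob}
Does every irreducible ordinary or Brauer character $\lambda$ of $L$ extend to its inertia group $N_\lambda$?
\end{prob}

When $\lambda$ extends, the characters of $N$ above it are parametrized by the characters of the relative Weyl group $N_\lambda/L$.
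Otherwise one has to work with a twisted group algebra.

The answer is known to be positive for several families of ordinary characters.
Lusztig \cite[Theorem 8.6]{Lu84} and Geck \cite{Ge93} settled cuspidal characters of split Levi subgroups.
Sp\"ath \cite{Sp09,Sp10} treated the centralizers of Sylow $d$-tori, type by type.
The $d$-split Levi subgroups were studied by Brough and Sp\"ath \cite{BS20} in type A and by Brough \cite{Br22} in type C.
Kaletha \cite{Ka19} handled non-singular characters of maximal tori, and Sp\"ath \cite{Sp23} added automorphisms to the cuspidal case in type D.
As far as we know, the problem has remained open for general $d$-split Levi subgroups, for general maximal tori, and for cuspidal Brauer characters of split Levi subgroups.
We solve it in all cases.

\begin{mainthm}\label{mainthm-1}
Let $\bG$, $F$ and $\bL$ be arbitrary, and let $\ell$ be any prime.
Then every irreducible ordinary character and every irreducible $\ell$-Brauer character of $L$ extends to its inertia group in $N$.
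\end{mainthm}

The inductive conditions for the counting conjectures also involve automorphisms.
Let $\bG\leq\tbG$ be a regular embedding and put $\tL=(\bL Z(\tbG))^F$.

\begin{mainthm}\label{mainthm-2}
Assume that $\bG$ is simple and simply connected.
Let $E$ be the group of field and graph automorphisms of $G$, and let $\hN$ be the stabilizer of $\bL$ in $G\rtimes E$.
Then there is an $\hN$-stable set $\cT_L$ of representatives of the $\tL$-orbits on $\Irr(L)$ such that every $\lambda\in\cT_L$ extends to $\hN_\lambda$.
In particular, the members of $\cT_L$ can be extended to their inertia groups in $N$ in an $\hN$-equivariant way.
\end{mainthm}

For $\bL=\bG$ this is the condition $A(\infty)$, established by Cabanes and Sp\"ath \cite{CS17A,CS17C,CS19,Sp25}, which we use as an input.
Theorem \ref{mainthm-2} does not by itself verify an inductive condition, since those also involve the characters of the relative Weyl groups.

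Our main application is to modular Harish-Chandra theory.
Geck, Hiss and Malle \cite{GHM96} described the endomorphism algebra of an induced cuspidal module up to a $2$-cocycle.
In characteristic zero this cocycle is trivial by the results of Lusztig and Geck quoted above.
We show that it is trivial in positive characteristic as well.

\begin{mainthm}\label{mainthm-3}
Let $k$ be an algebraically closed field of characteristic $\ell\neq p$.
Assume that $\bL$ is a Levi complement of an $F$-stable parabolic subgroup, and let $X$ be a cuspidal simple $kL$-module.
Then the $2$-cocycle of $\End_{kG}(R_L^G(X))$ is trivial, so this algebra is an untwisted extended Iwahori--Hecke algebra of $N_X/L$.
\end{mainthm}

The method resembles one used in Li's work on weights of symplectic groups \cite[\S\S2.C, 4.B, 5.B]{Li20}, which builds on \cite{CS17A}.
There one replaces $F$ by $vF$ for a carefully chosen element $v$ of the extended Weyl group.
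A local subgroup then becomes the product of a normal part and an explicit group that commutes with the field automorphisms.
Its characters are obtained by gluing representations of the two parts, with the conformal group controlling the diagonal automorphisms.

We construct such a twist for every Levi subgroup, without matrices.
The explicit group is replaced by the image of a group $B$, an extension of $\hN/L$ by the fundamental group of a hyperplane complement.
This group acts on $[\bL,\bL]$ by field and graph automorphisms and permutations of the factors, so gluing extends $\lambda$ to $L\rtimes B_\lambda$.
The first homology of a hyperplane complement is a permutation module, and this lets us descend from $B_\lambda$ to $\hN_\lambda$.
The only case-by-case result we use is $A(\infty)$, and for maximal tori it is not needed.

Several ingredients have precedents.
Twists taken from braid groups appear in \cite{BM97,Sp09} for regular elements.
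Braids normalizing a parabolic subgroup are studied in \cite{DM14}, following \cite{BH99}.
The successive use of eigenspaces in Lemma \ref{lem:central} resembles \cite{HN12} and the spaces of irregular types in \cite{BDR22}.
Lemma \ref{lem:descent} is an elementary counterpart of the fact, used by Bogomolov \cite{Bo88}, that a Brauer class on a smooth variety is detected on an open subset.
Other passages from ordinary to Brauer characters can be found in \cite{FS23,FW26}.

Section \ref{sec:pre} fixes notation and proves two lemmas on extensions.
The twisted groups are constructed in \S\ref{sec:twist}.
Theorems \ref{mainthm-1} and \ref{mainthm-2} are proved in \S\ref{sec:ext}.
In \S\ref{sec:app} we deduce Theorem \ref{mainthm-3} and a consequence for weights and blocks.


\section{Preliminaries}\label{sec:pre}

\subsection{}\label{subsec:clifford}
We write ${}^gx=gxg^{-1}$.
Suppose that a possibly infinite group $B$ acts on a finite group $K$, and that $\rho:K\to\GL(U)$ affords $\lambda\in\Irr(K)$.
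Then $\lambda$ extends to $K\rtimes B$ if and only if there is a homomorphism $r:B\to\GL(U)$ with
\begin{equation}\label{equ:intertwine}
r(b)\rho(x)r(b)^{-1}=\rho({}^bx)\qquad(b\in B,\ x\in K).
\end{equation}

\begin{lem}\label{lem:descent}
Let $K\unlhd M$ be finite groups and let $\tau:B\to M$ be a homomorphism with $M=K\tau(B)$.
Put $P=\tau^{-1}(K)$, and assume that $P/[P,P]$ has a $\Z$-basis permuted by $B$.
Let $B$ act on $K$ through $\tau$.
If $\lambda\in\Irr(K)$ extends to $K\rtimes B_\lambda$, then $\lambda$ extends to $M_\lambda$.
\end{lem}

\begin{proof}
We have $P\leq B_\lambda$ and $M_\lambda=K\tau(B_\lambda)$, so we may assume that $\lambda$ is $M$-invariant.
Take $\rho$ and $r$ as in \eqref{equ:intertwine}.
By Schur's lemma, $r(x)=\kappa(x)\rho(\tau(x))$ for $x\in P$, where $\kappa:P\to\C^\times$ is a homomorphism.
Conjugating this equation by $r(b)$ shows that $\kappa$ is $B$-invariant.

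Put $m=|B:P|$.
The map $\kappa$ is constant on each $B$-orbit of the given basis.
Choosing one $m$-th root for each orbit gives a $B$-invariant homomorphism $\kappa_0:P\to\C^\times$ with $\kappa_0^m=\kappa$.
Let $\psi:B\to\C^\times$ be the composite of the transfer $B\to P/[P,P]$ with $\kappa_0$.
The transfer of $x\in P$ is a product of $m$ conjugates of $x$, so $\psi(x)=\kappa(x)$.
Thus $r'=\psi^{-1}r$ satisfies \eqref{equ:intertwine} and agrees with $\rho\circ\tau$ on $P$.

Define $\hat\rho(x\tau(b))=\rho(x)r'(b)$ for $x\in K$ and $b\in B$.
If $x\tau(b)=x'\tau(b')$, then $y=b'b^{-1}$ lies in $P$ and $x=x'\tau(y)$.
Hence $\rho(x')r'(b')=\rho(x'\tau(y))r'(b)=\rho(x)r'(b)$, and $\hat\rho$ is well defined.
It is multiplicative by \eqref{equ:intertwine}, and it extends $\rho$.
\end{proof}

The next lemma needs no information about decomposition matrices.

\begin{lem}\label{lem:Brauer}
Let $K\unlhd M$ be finite groups and $\ell$ a prime.
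If every $\lambda\in\Irr(K)$ extends to $M_\lambda$, then every irreducible $\ell$-Brauer character $\varphi$ of $K$ extends to $M_\varphi$.
\end{lem}

\begin{proof}
The hypothesis passes to subgroups containing $K$, so we may assume that $M=M_\varphi$.
By a theorem of Brauer, $x\mapsto\varphi(x_{\ell'})$ is a generalized character of $K$; see \cite[Chapter 2]{Na98}.
It is $M$-invariant, so it is an integral combination of sums of $M$-orbits in $\Irr(K)$.
The orbit sum of $\lambda$ is the restriction of a character of $M$, namely of the one induced from an extension of $\lambda$ to $M_\lambda$.
Restricting to $\ell$-regular elements, we obtain
\[\varphi=\sum_{\xi\in\IBr(M)}a_\xi\Res^M_K\xi\qquad(a_\xi\in\Z).\]
If $\xi$ lies over $\varphi$, then $\Res^M_K\xi=e_\xi\varphi$ for some integer $e_\xi$.
Comparing coefficients of $\varphi$ shows that the integers $e_\xi$ have greatest common divisor $1$.

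Let $\mu\in H^2(M/K,\barF_\ell^\times)$ be the obstruction to extending $\varphi$.
By Clifford theory, each $e_\xi$ is the degree of a projective representation of $M/K$ with class $\mu^{-1}$.
Taking determinants gives $\mu^{e_\xi}=1$.
Therefore $\mu=1$.
\end{proof}

\subsection{}\label{subsec:groups}
We may assume that $\bG\neq1$, so that $F$ has infinite order.
Fix a maximal torus $\bT$ of $\bG$, with Weyl group $W$, root system $\Phi$ and base $\Delta$.
For each $\alpha\in\Delta$, fix a homomorphism $\SL_2\to\bG$ giving the root elements $x_{\pm\alpha}(c)$ and the coroot $\alpha^\vee$.
We call these data a \emph{pinning}.
Put $n_\alpha=x_\alpha(1)x_{-\alpha}(-1)x_\alpha(1)$.
Then
\begin{equation}\label{equ:SL2}
x_\alpha(u)x_{-\alpha}(-u^{-1})x_\alpha(u)=\alpha^\vee(u)n_\alpha\qquad(u\in\barF_p^\times).
\end{equation}
If $n\in N_\bG(\bT)$ sends $\alpha\in\Delta$ to $\alpha'\in\Delta$, then ${}^nx_{\pm\alpha}(c)=x_{\pm\alpha'}(u^{\pm1}c)$ for some $u\in\barF_p^\times$.

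An automorphism $e$ of the abstract group $\bG$ is called \emph{standard} if it stabilizes $\bT$ and
\[e(x_{\pm\alpha}(c))=x_{\pm e\alpha}(c^{p^{m_\alpha}})\qquad(\alpha\in\Delta,\ c\in\barF_p)\]
for some permutation $\alpha\mapsto e\alpha$ of $\Delta$ and some integers $m_\alpha$.
In this case $e(n_\alpha)=n_{e\alpha}$.
For a simple simply connected group, the standard automorphisms form the group generated by the field and graph automorphisms, the exceptional isogenies included.
We choose the pinning so that $F$ is standard; see \cite[\S11]{St68}.

Let $\bE$ be one of the following two groups:
\begin{enumerate}[(a)]\setlength{\itemsep}{0pt}
\item $\group{F}$;
\item the group of all standard automorphisms commuting with $F$, if $\bG$ is simple and simply connected.
\end{enumerate}
Put $E=\bE/\group{F}$.
This finite group is trivial in case (a), and in case (b) it is the group of field and graph automorphisms of $G$.
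Set $\Gamma=\bG\rtimes\bE$, so that $C_\Gamma(F)/\group{F}=G\rtimes E$.
In both cases we write
\[\hN=\big(C_\Gamma(F)\cap N_\Gamma(\bL)\big)/\group{F}.\]
Thus $\hN=N$ in case (a).

For $I\subseteq\Delta$, let $\bL_I$, $W_I$ and $\Phi_I$ be the corresponding Levi subgroup, Weyl group and root system.
The group $W\rtimes\bE$ permutes the root subgroups, and hence acts on $\Phi$.
Let $\cW$ be the stabilizer of $I$ in $W\rtimes\bE$.
Since $\bL_I$ is transitive on the pairs formed by one of its Borel subgroups and a maximal torus in it, we have
\begin{equation}\label{equ:normalizer}
N_\Gamma(\bL_I)/\bL_I\cong\cW.
\end{equation}

\subsection{}\label{subsec:Ainfty}
Let $\bH$ be semisimple and simply connected, with a pinning and a standard Steinberg endomorphism $F$.
Put $H=\bH^F$.
Let $\cA\leq\Aut(H)$ be the group induced by the standard automorphisms of $\bH$ that commute with $F$.
A \emph{diagonal transversal} is a set of representatives of the orbits of the diagonal automorphisms on $\Irr(H)$.

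\begin{thm}[Cabanes--Sp\"ath, Sp\"ath]\label{thm:Ainfty}
If $\bH$ is simple, there is an $\cA$-stable diagonal transversal $\cT\subseteq\Irr(H)$ such that every $\chi\in\cT$ extends to $H\rtimes\cA_\chi$.
\end{thm}

This is \cite[Theorem A]{Sp25}, which completes \cite[Theorem 4.1]{CS17A}, \cite[Theorem 3.1]{CS17C} and \cite[Theorem B]{CS19}.
The statement is immediate when $\cA$ is cyclic and all diagonal automorphisms are inner.
That covers the Suzuki and Ree groups, and all non-perfect groups $H$ except $\SL_2(3)$ and $\SU_3(2)$.
For $\SL_2(3)$ we have $\cA=1$.
For $\SU_3(2)$ we have $|\cA|=2$ and the diagonal orbits have odd size, so the statement holds there too.

\begin{cor}\label{cor:Ainfty}
Theorem \ref{thm:Ainfty} holds without the assumption that $\bH$ is simple.
\end{cor}

\begin{proof}
Write $H=\prod_iH_i$ according to the $F$-orbits on the simple factors of $\bH$.
Let $\bK_i$ be a simple factor in the $i$-th orbit, and let $d_i$ be the length of that orbit.
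Projection identifies $H_i$ with the group of fixed points of $F^{d_i}$ on $\bK_i$.
A standard automorphism that commutes with $F$ and stabilizes $H_i$ can be multiplied by a power of $F$ so that it stabilizes $\bK_i$.
Hence the stabilizer of $H_i$ in $\cA$ acts on $H_i$ through the group to which Theorem \ref{thm:Ainfty} applies.

Choose a transversal as in that theorem for one factor $H_i$ in each $\cA$-orbit, and transport it to the other factors.
The product $\cT$ of these sets is an $\cA$-stable diagonal transversal.
Let $\chi=\prod_i\chi_i\in\cT$, and let $\cA_{\chi,i}$ be the stabilizer of $H_i$ in $\cA_\chi$.
Then $\chi_i$, viewed as a character of $H$, extends to $H\rtimes\cA_{\chi,i}$.
Tensor induction to $H\rtimes\cA_\chi$ gives an extension of the product of the $\chi_j$ over the $\cA_\chi$-orbit of $i$.
The product of these extensions, one for each orbit, extends $\chi$.
\end{proof}

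\subsection{}\label{subsec:braid}
Let a group $J$ act on a path-connected space $X$ with base point $x$.
We denote by $\pi(X,J)$ the group of pairs $(g,\omega)$, where $g\in J$ and $\omega$ is a homotopy class of paths from $x$ to $gx$.
The product is $(g,\omega)(g',\omega')=(gg',\omega*g\omega')$.
There is an exact sequence
\[1\longrightarrow\pi_1(X)\longrightarrow\pi(X,J)\longrightarrow J\longrightarrow1,\]
and the resulting action of $J$ on $\pi_1(X)^{\mathrm{ab}}=H_1(X,\Z)$ is the natural one.
Equivariant maps and changes of base point induce homomorphisms compatible with the projections to $J$.

Let $V$ be the complexification of the geometric representation of the Coxeter group $W$.
We regard the roots as real unit vectors in $V$, and write $\alpha(v)$ for the bilinear product of $\alpha$ and $v$.
Thus $s_\alpha v=v-2\alpha(v)\alpha$, and $|\alpha(v)|\leq\|v\|$ for the Hermitian norm.
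Letting $\bE$ permute the basis $\Delta$, we obtain an action of $W\rtimes\bE$ on $V$ through a finite group of isometries.
Let $V^\reg$ be the set of vectors on which no root vanishes, with a base point $v_0$ in the real dominant chamber.

For $\alpha\in\Delta$, put
\[U_\alpha=\{v\in V\mid\alpha(v)\neq0,\ \operatorname{Im}\alpha(v)\geq0,\ \operatorname{Re}\gamma(v)>0\text{ for all }\gamma\in\Phi^+\setminus\{\alpha\}\}.\]
This subset of $V^\reg$ is star-shaped about any of its points with $\operatorname{Im}\alpha(v)>0$.
So there is a unique element $\bs_\alpha=(s_\alpha,\omega)$ of $\pi(V^\reg,W)$ with $\omega$ a path in $U_\alpha$.

By Brieskorn's theorem \cite{Br71}, $\pi(V^\reg,W)$ is presented by the generators $\bs_\alpha$ and the braid relations.
The dominant chamber is convex and $\bE$-stable.
Hence $\pi(V^\reg,W\rtimes\bE)=\pi(V^\reg,W)\rtimes\bE$, where ${}^e\bs_\alpha=\bs_{e\alpha}$.
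The elements $n_\alpha$ also satisfy the braid relations \cite{Ti66}.
We therefore have a homomorphism
\[t:\pi(V^\reg,W\rtimes\bE)\longrightarrow N_\bG(\bT)\rtimes\bE,\qquad\bs_\alpha\mapsto n_\alpha,\quad e\mapsto e,\]
which is compatible with the projections of both groups to $W\rtimes\bE$.


\section{Twisted groups}\label{sec:twist}

Throughout this section, $[\bG,\bG]$ is simply connected.
The derived subgroup of every Levi subgroup is then simply connected as well.

\subsection{}\label{subsec:ribbon}
Fix $I\subseteq\Delta$ and put $\Psi=\Phi\setminus\Phi_I$.
Let $V_I$ be the span of $I$ and let $A=V_I^\perp$.
No root in $\Psi$ vanishes identically on $A$.
Set
\begin{align*}
A^\reg&=\{a\in A\mid\alpha(a)\neq0\text{ for all }\alpha\in\Psi\},\\
V_I^\reg&=\{y\in V_I\mid\alpha(y)\neq0\text{ for all }\alpha\in\Phi_I\}.
\end{align*}
Both sets are path-connected and $\cW$-stable.
We give $[\bL_I,\bL_I]$ the pinning formed by the $x_{\pm\alpha}$ with $\alpha\in I$.

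\begin{lem}\label{lem:ribbon}
There is a homomorphism $t_I:\pi(A^\reg,\cW)\to N_\Gamma(\bL_I)$, compatible with the projections to $\cW$, whose image acts on $[\bL_I,\bL_I]$ by standard automorphisms.
\end{lem}

\begin{proof}
For $a\in A^\reg$, let $m(a)$ be the minimum of $1$ and the numbers $|\alpha(a)|$ with $\alpha\in\Psi$.
Define
\[j:V_I^\reg\times A^\reg\longrightarrow V,\qquad j(y,a)=\frac{m(a)}{1+\|y\|}\,y+a.\]
If $\alpha\in\Phi_I$, then $\alpha(j(y,a))$ is a positive multiple of $\alpha(y)$.
If $\alpha\in\Psi$, then
\begin{equation}\label{equ:small}
|\alpha(j(y,a))-\alpha(a)|<|\alpha(a)|.
\end{equation}
So $j$ takes values in $V^\reg$.
It is continuous and equivariant for $W_I\rtimes\cW$.

Let $y_0\in V_I$ be defined by $\alpha(y_0)=1$ for all $\alpha\in I$.
This vector is fixed by $\cW$.
As base point of $A^\reg$, take a real vector $a_0$ with $\alpha(a_0)>0$ for all $\alpha\in\Delta\setminus I$.
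By \eqref{equ:small}, $j(y_0,a_0)$ is dominant, and we take it as $v_0$.
For $\alpha\in I$, consider the path
\[\omega_\alpha(u)=y_0+(e^{\pi iu}-1)\alpha\qquad(0\leq u\leq1)\]
from $y_0$ to $s_\alpha y_0$.
Along it $\alpha$ takes the value $e^{\pi iu}$.
Its real part stays on the segment joining $y_0$ to $s_\alpha y_0$, so the other positive roots of $\Phi_I$ have positive real part.
In view of \eqref{equ:small}, the path $j(\omega_\alpha,a_0)$ lies in $U_\alpha$.

In the group $\pi(V_I^\reg\times A^\reg,W_I\rtimes\cW)$, define
\[\br_\alpha=(s_\alpha,(\omega_\alpha,a_0)),\qquad b^+=(w,(y_0,\omega))\quad\text{for }b=(w,\omega)\in\pi(A^\reg,\cW).\]
We have just seen that $j_*(\br_\alpha)=\bs_\alpha$.
The map $b\mapsto b^+$ is a homomorphism, and we put $t_I(b)=t(j_*(b^+))$.
This element lies over $w\in\cW$, so it normalizes $\bL_I$.

Since $w\omega_\alpha=\omega_{w\alpha}$ and $W_I$ acts trivially on $A$, both $b^+\br_\alpha$ and $\br_{w\alpha}b^+$ are equal to $(ws_\alpha,(\omega_{w\alpha},\omega))$.
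Applying $t\circ j_*$ gives
\[t_I(b)\,n_\alpha\,t_I(b)^{-1}=n_{w\alpha}\qquad(\alpha\in I).\]
On the other hand, $t_I(b)$ lies in $N_\bG(\bT)\rtimes\bE$.
So it sends $x_{\pm\alpha}(c)$ to $x_{\pm w\alpha}(u^{\pm1}c^{p^m})$ for some $u\in\barF_p^\times$ and $m\in\Z$ depending on $\alpha$.
By \eqref{equ:SL2}, it sends $n_\alpha$ to $(w\alpha)^\vee(u)n_{w\alpha}$.
Thus $(w\alpha)^\vee(u)=1$.
Simple coroots are injective because $[\bG,\bG]$ is simply connected, so $u=1$.
\end{proof}

\subsection{}\label{subsec:central}
We next lift an element of $\cW$ together with its whole centralizer.

\begin{lem}\label{lem:central}
Let $\phi\in\cW$ and $C=C_\cW(\phi)$.
There are an exact sequence
\[1\longrightarrow P_0\longrightarrow B_0\longrightarrow C\longrightarrow1\]
and a homomorphism $B_0\to\pi(A^\reg,\cW)$ lying over the inclusion $C\leq\cW$, with the following properties.
\begin{enumerate}[(1)]\setlength{\itemsep}{0pt}
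\item The group $P_0/[P_0,P_0]$ has a $\Z$-basis permuted by $B_0$.
\item Some central element $\beta$ of $B_0$ maps to $\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
The element $\phi$ acts on $A$ with finite order.
Let $A_1,\dots,A_r$ be its eigenspaces, in any fixed order, with eigenvalues $e^{2\pi i\theta_k}$ for real numbers $\theta_k$.
Write $a=\sum_ka_k$ with $a_k\in A_k$.
For $\alpha\in\Psi$, let $k(\alpha)$ be the least $k$ such that $\alpha$ is non-zero on $A_k$.
Define
\[Y=\{a\in A\mid\alpha(a_{k(\alpha)})\neq0\text{ for all }\alpha\in\Psi\}.\]
This is the complement in $A$ of finitely many complex hyperplanes.
The group $C$ stabilizes every $A_k$ and permutes $\Psi$, preserving the numbers $k(\alpha)$.
So it permutes these hyperplanes.

Put $B_0=\pi(Y,C)$ and $P_0=\pi_1(Y)$, with any base point $y$.
The group $H_1(Y,\Z)$ is free abelian on the positively oriented meridians of the hyperplanes \cite[Chapter 5]{OT92}.
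Complex linear maps preserve these orientations, and (1) follows.

For real $u$, set $f_u(a)=\sum_ke^{2\pi iu\theta_k}a_k$.
These maps preserve $Y$ and commute with $C$.
Moreover $f_0=1$ and $f_1=\phi$.
Let $\beta$ be the pair formed by $\phi$ and the path $u\mapsto f_u(y)$, $0\leq u\leq1$.
For $(c,\omega)\in B_0$, the square $(u,s)\mapsto f_u(\omega(s))$ is a homotopy between the paths of $(c,\omega)\beta$ and $\beta(c,\omega)$.
This proves (2).

It remains to give a continuous $C$-equivariant map $Y\to A^\reg$.
For $a\in Y$, let $m'(a)$ be the minimum of $1$ and the numbers $|\alpha(a_{k(\alpha)})|$ with $\alpha\in\Psi$.
Put
\[\delta(a)=\frac{m'(a)}{1+\sum_k\|a_k\|},\qquad h(a)=\sum_k\delta(a)^ka_k.\]
The function $\delta$ is continuous and $C$-invariant, and $0<\delta\leq1$.
If $\alpha\in\Psi$ and $k=k(\alpha)$, then
\[|\alpha(h(a))|\geq\delta(a)^k\Big(|\alpha(a_k)|-\delta(a)\sum_{l>k}\|a_l\|\Big)>0.\]
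So $h$ maps $Y$ to $A^\reg$.
After a change of base point in $A^\reg$, it induces the required homomorphism.
\end{proof}

\subsection{}\label{subsec:twist}
We can now twist an arbitrary $F$-stable Levi subgroup $\bL$.
Put $\bL_0=[\bL,\bL]$ and $L_0=\bL_0^F$.

\begin{prop}\label{prop:twist}
There are a pinning of $\bL_0$ for which $F$ is standard, a group $B$ and a homomorphism $\tau:B\to\hN$ with the following properties.
\begin{enumerate}[(1)]\setlength{\itemsep}{0pt}
\item $\hN=L\tau(B)$.
\item For $P=\tau^{-1}(L)$, the group $P/[P,P]$ has a $\Z$-basis permuted by $B$.
\item Each element of $\tau(B)$ acts on $L_0$ as a standard automorphism of $\bL_0$ that commutes with $F$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\bL=g\bL_Ig^{-1}$ with $g\in\bG$ and $I\subseteq\Delta$.
The element $F'=g^{-1}Fg$ of $\Gamma$ normalizes $\bL_I$.
Let $\phi\in\cW$ be its image under \eqref{equ:normalizer}.
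This element has infinite order, since it projects to $F\in\bE$.
Apply Lemma \ref{lem:central} to $\phi$ and compose with $t_I$.
We obtain $\tau_0:B_0\to N_\Gamma(\bL_I)$ with $\tau_0(\beta)\in\bL_IF'$.

By the Lang--Steinberg theorem, the coset $\bL_IF'$ is a single $\bL_I$-conjugacy class.
After multiplying $g$ on the right by an element of $\bL_I$, we may therefore assume that
\[F'=\tau_0(\beta).\]
Conjugation by $g$ identifies $(\bL_I,F')$ with $(\bL,F)$.
It also identifies $\hN$ with $N'/\group{F'}$, where $N'=C_\Gamma(F')\cap N_\Gamma(\bL_I)$.

As $\beta$ is central in $B_0$, we have $\tau_0(B_0)\leq N'$.
The projection $N'\to\cW$ has kernel $\bL_I^{F'}$, and its image lies in $C=C_\cW(\phi)$.
The subgroup $\tau_0(B_0)$ already maps onto $C$.
Hence $\hN/L\cong C/\group{\phi}$, and $\tau_0$ induces a homomorphism
\[\tau:B=B_0/\group{\beta}\longrightarrow\hN\]
satisfying (1).

The kernel of $B\to C/\group{\phi}$ is $P=P_0\group{\beta}/\group{\beta}$.
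Since $\phi$ has infinite order, $P_0\cap\group{\beta}=1$.
So $P\cong P_0$, compatibly with conjugation, and (2) follows from Lemma \ref{lem:central}.
Finally, by Lemma \ref{lem:ribbon}, all elements of $\tau_0(B_0)$ act on $[\bL_I,\bL_I]$ by standard automorphisms.
This applies to $F'$ itself.
Transporting the pinning by $g$ gives (3).
\end{proof}

\begin{rem}
Take $\bG=\SL_2$ and $F=F_p^f$, where $F_p$ is the standard Frobenius map over the prime field, and let $\bL$ be a non-split torus.
Then $Y=\C^\times$, and in case (b) we have $B_0=\group{\bs_\alpha}\times\group{F_p}$.
One may take $\beta=\bs_\alpha F_p^f$, which gives the familiar twist $n_\alpha F$.
\end{rem}


\section{Proofs of Theorems \ref{mainthm-1} and \ref{mainthm-2}}\label{sec:ext}

\subsection{}\label{subsec:transversal}
We keep the assumption that $[\bG,\bG]$ is simply connected, and allow both cases (a) and (b) of \S\ref{subsec:groups}.
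Fix a pinning of $\bL_0$ and a homomorphism $\tau:B\to\hN$ as in Proposition \ref{prop:twist}.
Let $\cA\leq\Aut(L_0)$ and $\cT\subseteq\Irr(L_0)$ be given by Corollary \ref{cor:Ainfty}.
Then $B$ acts on $L_0$ through $\cA$.
Define
\[\cT_L=\{\lambda\in\Irr(L)\mid\lambda\text{ lies over a member of }\cT\}.\]

The group $\tbL=\bL Z(\tbG)$ has connected center and derived subgroup $\bL_0$.
So $\bL_0\leq\tbL$ is a regular embedding, $\tL/L_0$ is abelian, and $\tL$ induces all diagonal automorphisms of $L_0$.
By Lusztig's theorem (\cite{Lu88}, \cite[Theorem 1.7.15]{GM20}), irreducible characters of $\tL$ restrict to $L_0$ without multiplicities.
Hence each $\lambda_0\in\Irr(L_0)$ extends to $\tL_{\lambda_0}$.
Gallagher's theorem now gives the following:
\begin{equation}\label{equ:multfree}
\text{every member of }\Irr(L_{\lambda_0}\mid\lambda_0)\text{ extends }\lambda_0\text{ and extends to }\tL_{\lambda_0}.
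\end{equation}

\begin{lem}\label{lem:transversal}
The set $\cT_L$ is $\hN$-stable and contains exactly one character from each $\tL$-orbit on $\Irr(L)$.
\end{lem}

\begin{proof}
The set is stable under $L$ and under $\tau(B)$, hence under $\hN$.
It meets every $\tL$-orbit because $\cT$ does.

Suppose that $\lambda$ and ${}^x\lambda$ both lie in $\cT_L$, where $x\in\tL$.
The members of $\cT$ below them are $\tL$-conjugate, so they are the same character $\lambda_0$.
Then ${}^x\lambda_0$ and $\lambda_0$ both lie below ${}^x\lambda$, whence $x\in L\tL_{\lambda_0}$.
By \eqref{equ:multfree}, $\tL_{\lambda_0}$ fixes the Clifford correspondent of $\lambda$ over $\lambda_0$.
Thus ${}^x\lambda=\lambda$.
\end{proof}

\begin{prop}\label{prop:extend}
Every $\lambda\in\cT_L$ extends to $\hN_\lambda$.
\end{prop}

\begin{proof}
Let $\lambda_0\in\cT$ lie below $\lambda$, and put $L_1=L_{\lambda_0}$.
Let $\lambda_1\in\Irr(L_1\mid\lambda_0)$ be the Clifford correspondent of $\lambda$, afforded by $\rho:L_1\to\GL(U)$.
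By \eqref{equ:multfree}, the restriction of $\rho$ to $L_0$ is irreducible and affords $\lambda_0$.

Let $b\in B_\lambda$.
Then ${}^b\lambda_0$ belongs to $\cT$, and it is $L$-conjugate to $\lambda_0$ because it lies below $\lambda$.
Hence ${}^b\lambda_0=\lambda_0$.
It follows that $b$ normalizes $L_1$ and fixes $\lambda_1$.

Thus $B_\lambda$ acts on $L_0$ through $\cA_{\lambda_0}$.
By Corollary \ref{cor:Ainfty}, there is a homomorphism $r:B_\lambda\to\GL(U)$ with
\begin{equation}\label{equ:glue}
r(b)\rho(x)r(b)^{-1}=\rho({}^bx)
\end{equation}
for all $x\in L_0$.
Since $b$ fixes $\lambda_1$, some operator $r'\in\GL(U)$ satisfies $r'\rho(x)r'^{-1}=\rho({}^bx)$ for all $x\in L_1$.
By Schur's lemma for $L_0$, the operator $r'$ is a scalar multiple of $r(b)$.
So \eqref{equ:glue} holds for all $x\in L_1$.

Therefore $\lambda_1$ extends to $L_1\rtimes B_\lambda$.
This subgroup has index $|L:L_1|$ in $L\rtimes B_\lambda$, and the induced representation restricts to $L$ with character $\lambda$.
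So $\lambda$ extends to $L\rtimes B_\lambda$.
By Proposition \ref{prop:twist}, Lemma \ref{lem:descent} applies to $L\unlhd\hN$, and $\lambda$ extends to $\hN_\lambda$.
\end{proof}

\subsection{}\label{subsec:proofs}
The two theorems now follow.

\begin{proof}[Proof of Theorem \ref{mainthm-2}]
The first assertion is case (b) of Lemma \ref{lem:transversal} and Proposition \ref{prop:extend}.
For the second, choose one character $\lambda$ in each $\hN$-orbit of $\cT_L$.
Extend it to $\hN_\lambda$ and restrict to $N_\lambda$.
The resulting extension is $\hN_\lambda$-invariant, so it can be transported to the rest of the orbit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm-1}]
By Lemma \ref{lem:Brauer}, it is enough to treat ordinary characters.
Assume first that $[\bG,\bG]$ is simply connected.
The group $\tL$ normalizes both $L$ and $N$, so the assertion is invariant under conjugation by $\tL$.
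By Lemma \ref{lem:transversal}, we may assume that $\lambda\in\cT_L$.
Case (a) of Proposition \ref{prop:extend} then applies.

In general, there is a connected reductive group $\bG'$ with simply connected derived subgroup, a Steinberg endomorphism of $\bG'$ again denoted by $F$, and an $F$-equivariant surjection $\bG'\to\bG$ whose kernel is a central torus \cite[Proposition 1.7.13]{GM20}.
Let $\bL'$ be the preimage of $\bL$, which is an $F$-stable Levi subgroup.
Since the kernel is connected, the maps $\bL'^F\to L$ and $N_{\bG'^F}(\bL')\to N$ are surjective.
They have the same kernel.
By the first case, the inflation of $\lambda$ to $\bL'^F$ extends to its inertia group.
This extension is trivial on the common kernel, so it descends to an extension of $\lambda$ to $N_\lambda$.
\end{proof}


\section{Harish-Chandra series and blocks}\label{sec:app}

\subsection{}\label{subsec:HC}
Let $k$, $\bL$ and $X$ be as in Theorem \ref{mainthm-3}, and put $W(L,X)=N_X/L$.
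We recall the structure theorem of Howlett and Lehrer \cite{HL80}, proved for positive characteristic in \cite[\S3]{GHM96}; see also \cite[Chapter 3]{CE04}.

There is a decomposition $W(L,X)=W_1\rtimes\Omega$, where $(W_1,S_1)$ is a Coxeter system and $\Omega$ normalizes $S_1$.
The algebra $\End_{kG}(R_L^G(X))$ has a basis $(T_w)$ indexed by $W(L,X)$.
Its multiplication is that of the extended Iwahori--Hecke algebra $\cH(W_1)\rtimes\Omega$, for suitable non-zero parameters, twisted by a $2$-cocycle of $W(L,X)$.
This cocycle comes from the factor set of a projective representation of $N_X$ extending $X$, and it can be taken to be trivial if $X$ extends to a $kN_X$-module.

\begin{proof}[Proof of Theorem \ref{mainthm-3}]
By Theorem \ref{mainthm-1}, applied to the character or Brauer character of $X$, the module $X$ extends to $N_X$.
Hence $\End_{kG}(R_L^G(X))\cong\cH(W_1)\rtimes\Omega$.
\end{proof}

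In particular, this algebra has a one-dimensional representation, which sends $T_s$ to $-1$ for $s\in S_1$ and is trivial on $\Omega$.
So $R_L^G(X)$ always has an indecomposable summand of multiplicity one.

\subsection{}\label{subsec:blocks}
We end with a consequence for the local structure of blocks.

\begin{cor}\label{cor:blocks}
Assume that $[\bG,\bG]$ is simply connected and that $\ell\neq p$ is a good prime for $\bG$.
Let $R$ be an abelian $\ell$-subgroup of $G$.
\begin{enumerate}[(1)]\setlength{\itemsep}{0pt}
\item Every $\theta\in\Irr(C_G(R))$ extends to $N_G(R)_\theta$.
\item If $\theta$ is inflated from a defect zero character of $C_G(R)/R$, then the weights $(R,\varphi)$ with $\varphi$ over $\theta$ are in bijection with the defect zero characters of $N_G(R)_\theta/C_G(R)$.
\item If $R$ is a defect group of an $\ell$-block of $G$ with inertial quotient $\cI$, then the K\"ulshammer--Puig class of the block at $R$ is trivial.
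Over an algebraically closed field $k$ of characteristic $\ell$, its Brauer correspondent is Morita equivalent to $k(R\rtimes\cI)$.
\end{enumerate}
\end{cor}

\begin{proof}
The centralizer in $\bG$ of an $\ell$-element is connected \cite[\S8]{St68}, and it is a Levi subgroup because $\ell$ is good \cite[Proposition 2.1]{GH91}.
Levi subgroups inherit both hypotheses.
By induction on the number of generators of $R$, the group $\bL=C_\bG(R)$ is an $F$-stable Levi subgroup.
Since $N_G(R)\leq N_G(\bL)$, part (1) follows from Theorem \ref{mainthm-1}.
Part (2) follows from (1) by the theorems of Clifford and Gallagher.

The class in (3) is, up to inversion, the obstruction to extending the canonical character of the block from $C_G(R)$ to its inertia group in $N_G(R)$.
It vanishes by (1).
By K\"ulshammer's theorem \cite{Ku85}, the Brauer correspondent is Morita equivalent to the group algebra of $R\rtimes\cI$ twisted by this class.
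\end{proof}

The two hypotheses of Corollary \ref{cor:blocks} serve only to make $C_\bG(R)$ a Levi subgroup.
Its conclusions hold at any prime $\ell\neq p$ for every abelian $\ell$-subgroup with this property.


\end{document}
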